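# Tight Bounds for Non-Clairvoyant Makespan on Unrelated Machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We minimize the makespan of $n$ jobs of unknown size on $m$ unrelated machines, where a job may be killed and restarted. Shmoys, Wein and Williamson (FOCS 1991) proved that the deterministic competitive ratio lies between $\Omega(\log m)$ and $O(\log n)$, and left this gap open. We show that the ratio is $\Theta(\log m)$. We also determine the randomized ratio, which is $\Theta(\log m/\log\log m)$ on both related and unrelated machines. These results also hold if preemption is allowed, and the deterministic ratio is then $(1+o(1))\ln m$.

## 1. Introduction

### The problem

There are $m\ge2$ machines and $n$ jobs. Machine $i$ processes job $j$ at a known speed $s_{ij}\ge0$. The job has a size $p_j>0$, which is revealed only when it completes. At any time, a machine runs at most one job and a job runs on at most one machine. The machines are *related* if $s_{ij}$ depends only on $i$.

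A *restart* algorithm may kill a job, losing all work done on it. A *preemptive* algorithm keeps this work and may resume the job on any machine. A preemptive algorithm can simulate a restart algorithm, because retained work only makes a job finish, and reveal its size, earlier.

Let OPT be the optimal preemptive makespan when the sizes are known. Our upper bounds are relative to OPT. Our lower bounds hold even relative to the optimal non-preemptive makespan. Randomized algorithms face an oblivious adversary.

### Previous results

Davis and Jaffe [4] gave an $O(\sqrt m)$-competitive algorithm that never interrupts a job. Shmoys, Wein and Williamson [14] introduced restarts and obtained $O(\log n)$ on unrelated machines. On related machines they obtained $O(\log m)$, together with a deterministic lower bound of $\Omega(\log m)$ that holds even with preemption. They posed the gap for unrelated machines as an open problem, observing that it would suffice to reduce the number of jobs to $\mathrm{poly}(m)$.

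More recent work shows that the preemptive Proportional Fairness rule is also $O(\log n)$-competitive ([13]; see [9, §1.2]). To our knowledge, the best upper bound for unrelated machines has remained $O(\min\{\log n,\sqrt m\})$, even with both preemption and randomization. Nor was a randomized ratio of $o(\log m)$ known for related machines.

### New results

**Theorem 1.** There is a deterministic $O(\log m)$-competitive restart algorithm on unrelated machines.

**Theorem 2.** There is a randomized $O(\log m/\log\log m)$-competitive restart algorithm on unrelated machines.

Both algorithms run in polynomial time (expected, for Theorem 2). Both guarantees also hold when jobs arrive online.

**Theorem 3.** Every randomized algorithm has competitive ratio $\Omega(\log m/\log\log m)$, even with preemption and on related machines.

**Theorem 4.** With all jobs available at time zero, there is a deterministic $(1+\ln m)$-competitive preemptive algorithm on unrelated machines. For $m\ge3$, every deterministic preemptive algorithm has ratio at least $\ln m-\ln\lceil\ln m\rceil-1$, even if all speeds are 0 or 1.

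These theorems determine the order of the competitive ratio in all four models: deterministic or randomized, with restarts or with preemption. We determine the leading constant only in the deterministic preemptive model.

The same tools apply to total weighted completion time. Constant ratios for this objective were known on unrelated machines with preemption [9]. With restarts, they were known on a single machine and on identical machines [8, 10]. We obtain a constant ratio with restarts on unrelated machines.

**Theorem 5.** Suppose a positive lower bound on all processing times is known. Then there is a deterministic $O(1)$-competitive restart algorithm for $\sum_j w_jC_j$ on unrelated machines with online arrivals.

The known lower bound, or else infinitesimally short runs, is necessary even on one machine [10].

### Method

The algorithms of Theorems 1 and 2 share their outline with the *regime-aware routing* idea of Feng, Liu, Yang and Zhang [6], developed for KV-cache scheduling. Jobs first run, under a cap, in a scheduler suited to one regime. A job that reaches the cap is killed and routed to a scheduler for another regime. The whole process restarts in stages of doubling length.

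Our first scheduler is a *filter*. It handles arbitrarily many jobs and passes on only $\mathrm{poly}(m)$ of them, which is the reduction asked for in [14]. Our second scheduler is a market in which jobs buy uninterrupted machine time. Markets were used for preemptive non-clairvoyant scheduling in [7].

The main new step is Proposition 11. With equal budgets, a market round reduces the number of unfinished jobs by a constant factor. If each job draws one random budget and keeps it, a suitable potential falls by a factor $\Theta(\log m)$ per round.

## 2. Preliminaries

Except in Section 6, we rescale each job's size and speeds so that $\max_i s_{ij}=1$. We write $\|\cdot\|$ for the $\ell_1$ norm, compare vectors coordinatewise, and put $p(U)=\sum_{j\in U}p_j$. Set

$$q=\lceil\log_2m\rceil,\qquad \rho=1+\frac1{2q+2}.$$

Then $2^q\ge m$, $q+1\le m$ and $\rho^{q+1}<2$.

Given a guess $T$ for OPT, we measure time and work in units of $T$. Call a job set *feasible* if, ignoring release dates, it has a preemptive schedule of length 1. If $t_{ij}$ is the time that job $j$ spends on machine $i$ in that schedule, then

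$$\sum_i s_{ij}t_{ij}=p_j,\qquad \sum_i t_{ij}\le1,\qquad \sum_jt_{ij}\le1. \tag{1}$$

Subsets of feasible sets are feasible. By (1), every nonempty feasible set $U$ satisfies

$$p(U)\le\sum_i\max_{j\in U}s_{ij}\le m. \tag{2}$$

A *trial of length $H\ge1$* is a restart procedure that runs for $H$ time units and completes any feasible input with probability at least $3/4$. We cut it off or add idle time so that its length is exactly $H$ on every input.

**Lemma 6.** A trial of length $H$ yields a $6H$-competitive algorithm, even with online arrivals. The algorithm is deterministic if the trial is.

*Proof.* Run an earliest-released job to completion on its fastest machine. It finishes at a time $T_0\le\mathrm{OPT}$. For $k=0,1,\dots$, run a fresh trial with guess $T_k=2^kT_0$ on the jobs that are released and unfinished when the trial starts. Trial $k$ starts at time $T_0+H(T_k-T_0)$, which lies in $[T_k,HT_k]$.

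Let $k$ be the first index with $T_k\ge\mathrm{OPT}$, so $T_k<2\,\mathrm{OPT}$. From trial $k$ on, all jobs have been released and the input is feasible. Each such trial therefore finishes all jobs with conditional probability at least $3/4$. The expected makespan is at most

$$HT_k+\sum_{h\ge0}4^{-h}\,2^hHT_k=3HT_k\le6H\cdot\mathrm{OPT}.\qquad\square$$

## 3. A market for uninterrupted time

Fix a job set $J$, budgets $a_j>0$ and a parameter $\varepsilon>0$. For prices $\lambda\in\mathbb R^m_{>0}$, define

$$d_{ij}(\lambda)=\min\{4,\;a_j/\lambda_i\},\qquad z_{ij}(\lambda)=s_{ij}d_{ij}(\lambda),\qquad x_{ij}(\lambda)=\frac{z_{ij}(\lambda)^q}{\sum_k z_{kj}(\lambda)^q}.$$

Job $j$ can afford a slot of length $d_{ij}$ on machine $i$, and this slot offers work $z_{ij}$. The distribution $x_{\cdot j}$ favors the best offers.

For a *spending vector* $u\in\mathbb R^J_{\ge0}$, define the revenue of machine $i$ by

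$$R_i(\lambda,u)=\frac{\varepsilon}{m}+\sum_j u_jx_{ij}(\lambda).$$

For $A\subseteq J$, let $a^A$ be the vector that equals $a$ on $A$ and zero elsewhere. The algorithm uses only spending vectors of this form, but the analysis needs general ones.

**Lemma 7 (equilibrium).** For each $u\ge0$, there is a unique price vector $F(u)$ with $R(F(u),u)=32F(u)$. It satisfies $\|F(u)\|=(\varepsilon+\|u\|)/32$. If $v\le u$, then $F(v)\le F(u)$.

*Proof.* The revenues always sum to $\varepsilon+\|u\|$, which gives the norm identity. It also shows that the continuous map $\lambda\mapsto R(\lambda,u)/32$ sends the nonempty compact convex set

$$\{\lambda:\ \lambda_i\ge\varepsilon/(32m)\text{ for all }i,\ \ \|\lambda\|=(\varepsilon+\|u\|)/32\}$$

into itself. Brouwer's theorem gives a fixed point.

Let $\lambda$ and $\lambda'$ be fixed points for $v$ and $u$ respectively, where $v\le u$. Suppose $S=\{i:\lambda_i>\lambda_i'\}$ is nonempty. We have $z_{ij}(\lambda)\le z_{ij}(\lambda')$ for $i\in S$, and the reverse inequality for $i\notin S$. Hence $\sum_{i\in S}x_{ij}(\lambda)\le\sum_{i\in S}x_{ij}(\lambda')$ for every $j$.

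Summing revenues over $S$ gives $\sum_{i\in S}\lambda_i\le\sum_{i\in S}\lambda'_i$, a contradiction. So $\lambda\le\lambda'$. Taking $v=u$ gives uniqueness. $\square$

We use the rounding theorem of Lenstra, Shmoys and Tardos [12] in the following form.

> Suppose $y_{ij}\ge0$, $\sum_i y_{ij}=1$ for each $j$, and $0\le d_{ij}\le D$. In polynomial time, each job $j$ can be assigned to a machine $i$ with $y_{ij}>0$ so that the values $d_{ij}$ assigned to each machine $i$ sum to at most $\sum_jy_{ij}d_{ij}+D$.

**Lemma 8 (market round).** Given $A\subseteq J$, and without knowing the sizes, we can compute prices $\lambda\le F(a^A)$ and a schedule of length 132 with the following property. Every $j\in A$ receives one uninterrupted slot that offers work at least $z_j/2$, where $z_j=\max_i z_{ij}(\lambda)$.

*Proof.* Write $u=a^A$ and $F=F(u)$. Start with $\lambda_i=\varepsilon/(32m)\le F_i$ for all $i$. While some machine has $R_i(\lambda,u)>64\lambda_i$, multiply its price by $\rho$.

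This preserves $\lambda\le F$. Indeed, suppose that $\lambda\le F$ and $F_i<\rho\lambda_i$. Then $z_{ij}(\lambda)\le\rho z_{ij}(F)$, and $z_{kj}(\lambda)\ge z_{kj}(F)$ for all $k$. Thus $x_{ij}(\lambda)\le\rho^qx_{ij}(F)$, and

$$R_i(\lambda,u)\le\rho^qR_i(F,u)=32\rho^qF_i<64\lambda_i.$$

So this price is not raised. The process therefore stops after at most $m\log_\rho\big(m(1+\|u\|/\varepsilon)\big)$ steps, which is polynomial in all our applications.

At the final prices, call machine $i$ *admissible* for $j$ if $z_{ij}\ge z_j/2$. Inadmissible machines contribute at most $m2^{-q}z_j^q\le z_j^q$ to $\sum_i z_{ij}^q$. Admissible machines contribute at least $z_j^q$. Conditioning $x_{\cdot j}$ on the admissible machines thus gives a distribution $y_{\cdot j}\le2x_{\cdot j}$. For each $i$,

$$\sum_{j\in A}y_{ij}d_{ij}\le\frac{2}{\lambda_i}\sum_{j\in A}a_jx_{ij}\le\frac{2R_i(\lambda,u)}{\lambda_i}\le128.$$

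Apply the rounding theorem with $D=4$. Give each job a slot of length $d_{ij}$ on its assigned machine $i$. $\square$

A job *survives* the round if it does not complete in its slot. It is then killed.

For the analysis, fix a feasible set $G\subseteq J$ and numbers $t_{ij}$ satisfying (1) for $G$, chosen without reference to the budgets. Put $t_{ij}=0$ for $j\notin G$. Define the *threshold* of job $j$ by

$$b_j(u)=4\sum_i t_{ij}F_i(u).$$

**Lemma 9 (thresholds).**

- **(a)** A job $j\in A\cap G$ survives a market round on $A$ only if $a_j<b_j(a^A)$.
- **(b)** $\|b(u)\|\le(\varepsilon+\|u\|)/8$.
- **(c)** If $v\le u$, then $b(v)\le b(u)$ and $\|b(u)-b(v)\|\le\|u-v\|/8$.
- **(d)** If $u_j=0$, then the vector $b(u)$ does not depend on $a_j$.

*Proof.* At the prices of Lemma 8, we have $s_{ij}=z_{ij}/d_{ij}\le z_j(1/4+\lambda_i/a_j)$. By (1) and $\lambda\le F(a^A)$,

$$p_j=\sum_i s_{ij}t_{ij}\le\frac{z_j}{4}\left(1+\frac{b_j(a^A)}{a_j}\right).$$

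If $b_j(a^A)\le a_j$, then $p_j\le z_j/2$ and the job completes. This proves (a).

Since $\sum_jt_{ij}\le1$, we have $\|b(u)\|\le4\|F(u)\|$ and $\|b(u)-b(v)\|\le4\|F(u)-F(v)\|$. For $v\le u$, Lemma 7 gives $F(v)\le F(u)$, and hence

$$\|F(u)-F(v)\|=\|F(u)\|-\|F(v)\|=\|u-v\|/32.$$

This proves (b) and (c).

Finally, $a_j$ enters the equations defining $F(u)$ only through the terms $u_jx_{ij}$. This proves (d). $\square$

Parts (a) and (b) immediately give the following.

**Corollary 10.** In a market round on a nonempty set $A$ with $\varepsilon=\|a^A\|$, the survivors in any fixed feasible set have total budget at most $\|a^A\|/4$.

## 4. The deterministic algorithm

*Proof of Theorem 1.* We construct a trial and analyze it on a feasible input.

**Filter.** Place all jobs in a pool and run $q+1$ rounds of length 1. Whenever machine $i$ is free, it removes from the pool a job with the largest $s_{ij}$ and starts it. It idles if no pool job has positive speed on it. This is the efficiency rule of [4]. At the end of each round, kill the at most $m$ running jobs and route them to the market. They do not return to the pool.

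Let $U$ and $U'$ be the pool before and after a round, and suppose $U'\neq\emptyset$. Put $\sigma_i=\max_{j\in U'}s_{ij}$. The jobs of $U'$ were available throughout the round, so machine $i$ always worked at speed at least $\sigma_i$. All this work went to jobs of $U\setminus U'$, each of which ran once. Hence

$$p(U)-p(U')\ \ge\ \sum_i\sigma_i\ \ge\ \max\{p(U'),1\}.$$

The last inequality uses (2) and the normalization $\max_i s_{ij}=1$.

So a round that leaves the pool nonempty begins with $p(U)>1$ and at least halves $p(U)$. Initially $p(U)\le m\le2^q$. The pool is therefore empty after $q+1$ rounds.

**Market.** At most $m(q+1)\le m^2\le4^q$ jobs have been routed. Run $q+1$ market rounds, each on the set $A$ of routed jobs that are still unfinished, with unit budgets and $\varepsilon=|A|$. By Corollary 10, each round leaves at most a quarter of these jobs, so all of them complete.

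The trial has length $133(q+1)$, and Lemma 6 applies. $\square$

## 5. The randomized algorithm

Both parts of the deterministic trial take logarithmic time, so we must improve both.

### 5.1 Random budgets

**Proposition 11.** Let $B\ge16$ be an integer, and let $J$ be a feasible set of at most $2^B$ jobs. Draw the budgets once, independently and uniformly from $\{1,2,4,\dots,2^{B-1}\}$. With $\varepsilon=1$, run $\lceil3B/\log_2B\rceil$ market rounds, each on the jobs that are still unfinished. Then all jobs complete with probability at least $9/10$.

The gain comes from a geometric sum. For every fixed $x\ge0$,

$$\mathbb E\big[a_j\,\mathbf 1\{a_j<x\}\big]\le\frac{2x}{B}. \tag{3}$$

We cannot apply (3) directly to the threshold of $j$. The budget $a_j$ affects which other jobs survive, and so affects all later prices. We therefore dominate the algorithm by a Lipschitz process, in which the total influence of one job stays bounded.

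*Proof.* We use Lemma 9 with $G=J$.

**Step 1: a dominating process.** Define

$$\varphi_j(x)=\min\{a_j,\ \max\{0,\ 2x-a_j\}\}.$$

This function is nondecreasing and 2-Lipschitz. It equals 0 for $x\le a_j/2$ and equals $a_j$ for $x\ge a_j$. Set

$$u^0=a,\qquad u_j^{r+1}=\varphi_j\big(b_j(u^r)\big).$$

Let $A_r$ be the set of jobs unfinished after $r$ rounds. We claim that $a^{A_r}\le u^r$. This holds for $r=0$. If it holds for $r$ and $j\in A_{r+1}$, then Lemma 9(a,c) gives $a_j<b_j(a^{A_r})\le b_j(u^r)$. Hence $u_j^{r+1}=a_j$, which proves the claim.

**Step 2: leaving one job out.** Fix $j$. Define $v^r$ by the same initial values and recursion as $u^r$, except that $v_j^r=0$ for all $r\ge0$.

By induction and Lemma 9(d), both $v^r$ and $b(v^r)$ are functions of $(a_k)_{k\ne j}$ alone. By induction and Lemma 9(c), $v^r\le u^r$. Moreover,

$$\|u^{r+1}-v^{r+1}\|\le a_j+2\|b(u^r)-b(v^r)\|\le a_j+\tfrac14\|u^r-v^r\|.$$

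Since $\|u^0-v^0\|=a_j$, it follows that $\|u^r-v^r\|\le2a_j$ for all $r$. Another application of Lemma 9(c) gives

$$b_j(v^r)\le b_j(u^r)\le b_j(v^r)+a_j/4. \tag{4}$$

**Step 3: contraction.** If $u_j^{r+1}>0$, then $b_j(u^r)>a_j/2$, and (4) gives $a_j<4b_j(v^r)$. Therefore

$$u_j^{r+1}\le a_j\,\mathbf 1\{a_j<4b_j(v^r)\}.$$

The threshold $4b_j(v^r)$ is independent of $a_j$. Condition on the other budgets, apply (3), and then use the left inequality in (4):

$$\mathbb E\,u_j^{r+1}\le\frac8B\,\mathbb E\,b_j(v^r)\le\frac8B\,\mathbb E\,b_j(u^r).$$

The resulting bound involves only the process $u$, so we can sum it over $j$. By Lemma 9(b),

$$\mathbb E\|u^{r+1}\|\le\frac{1+\mathbb E\|u^r\|}{B}.$$

We have $\|u^0\|\le4^B$. For $r=\lceil3B/\log_2B\rceil$, we obtain

$$\mathbb E\|u^r\|\le4^BB^{-r}+\frac1{B-1}\le2^{-B}+\frac1{15}<\frac1{10}.$$

If $A_r\neq\emptyset$, then $\|u^r\|\ge1$ by Step 1. Markov's inequality completes the proof. $\square$

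### 5.2 A filter of constant length

To *probe* job $j$, run it until it completes or has received work $m^{-8}$, and kill it if it is unfinished. Put $\bar p_j=\min\{p_j,m^{-8}\}$. A probe on machine $i$ takes time $\bar p_j/s_{ij}$ and reveals $\bar p_j$.

**Proposition 12.** There is a randomized procedure that, on a feasible input, probes every job within time 24 with probability at least $9/10$.

The procedure learns machine prices from a sample. This follows the approach of [5] and of work on proportional allocation [1, 3, 11].

*Proof.* **An assignment rule.** Let $E_j=\{i:s_{ij}\ge1/m\}$. For $\mu\in\mathbb R^m_{>0}$ and $i\in E_j$, define

$$c_{ij}=\frac{\mu_i}{s_{ij}},\qquad \pi_{ij}(\mu)=\frac{c_{ij}^{-q}}{\sum_{k\in E_j}c_{kj}^{-q}},\qquad h_{ij}(\mu)=\frac{\pi_{ij}(\mu)\,\bar p_j}{s_{ij}}.$$

Set $\pi_{ij}=h_{ij}=0$ for $i\notin E_j$. If each job $j$ is probed on a machine drawn from $\pi_{\cdot j}(\mu)$, then machine $i$ has expected load $\ell_i(\mu)=\sum_jh_{ij}(\mu)$. We claim that

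$$\sum_i\mu_i\ell_i(\mu)\le4\|\mu\|\qquad\text{for every }\mu. \tag{5}$$

Let $c_j=\min_{i\in E_j}c_{ij}$. By Jensen's inequality,

$$\sum_{i\in E_j}\pi_{ij}c_{ij}\le\Big(\sum_{i\in E_j}\pi_{ij}c_{ij}^q\Big)^{1/q}=\Big(\frac{|E_j|}{\sum_{k\in E_j}c_{kj}^{-q}}\Big)^{1/q}\le m^{1/q}c_j\le2c_j.$$

For $i\in E_j$, we have $s_{ij}c_j\le\mu_i$. Job $j$ has a machine of speed 1, so $c_j\le\|\mu\|$, and hence $s_{ij}c_j\le\|\mu\|/m$ for $i\notin E_j$. By (1),

$$\sum_i\mu_i\ell_i(\mu)\le2\sum_jp_jc_j=2\sum_{i,j}t_{ij}s_{ij}c_j\le2\sum_i\Big(\mu_i+\frac{\|\mu\|}m\Big)=4\|\mu\|.$$

This proves (5).

**The procedure.**

1. Put each job in a sample $S$ independently with probability $1/m$. Probe the sampled jobs one at a time, each on its fastest machine. We can now evaluate $\hat\ell_i(\mu)=m\sum_{j\in S}h_{ij}(\mu)$ for any $\mu$.
2. Start with $\mu=(1,\dots,1)$. While some machine has $\hat\ell_i(\mu)>20$, multiply $\mu_i$ by $\rho$. Give up if $\|\mu\|>2m$.
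3. Assign each job $j\notin S$ independently to a machine drawn from $\pi_{\cdot j}(\mu)$. Each machine probes its jobs consecutively.

Each raise in step 2 increases $\|\mu\|$ by at least $\rho-1$, so there are $O(mq)$ raises.

**Concentration.** Suppose $X_j\in[0,m^2\bar p_j]$ are independent. By (2),

$$\sum_j(m^2\bar p_j)^2\le m^4\cdot m^{-8}\cdot m=m^{-3}.$$

Hoeffding's inequality therefore gives

$$\Pr\Big[\,\Big|\sum_j(X_j-\mathbb EX_j)\Big|>1\Big]\le2e^{-2m^3}. \tag{6}$$

Let $\Gamma$ be the set of vectors whose entries are powers of $\rho$ in $[1,4m]$. Each entry has at most $1+(2q+3)\ln(4m)\le m^4$ possible values, so $|\Gamma|\le m^{4m}$.

Step 1 has expected duration at most 1, by (2). Apply (6) to this duration, and to $\hat\ell_i(\mu)$ for every $i$ and every $\mu\in\Gamma$. The latter is valid because $h_{ij}\le m\bar p_j$. Outside the corresponding failure events, step 1 takes time at most 2, and

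$$|\hat\ell_i(\mu)-\ell_i(\mu)|\le1\qquad\text{for all }i\text{ and all }\mu\in\Gamma. \tag{7}$$

**Under (7), step 2 does not give up.** Raising $\mu_i$ reduces $\hat\ell_i$ by a factor of at most $\rho^q<2$. Raising another price does not reduce $\hat\ell_i$. Thus every machine whose price has ever been raised has $\hat\ell_i>10$. All other machines have price 1.

If $\|\mu\|\le2m$ before a raise, then $\mu\in\Gamma$ after it. By (5) and (7), the new vector satisfies

$$10(\|\mu\|-m)\le\sum_i\mu_i\hat\ell_i(\mu)\le5\|\mu\|.$$

So $\|\mu\|\le2m$ again. Step 2 therefore ends with $\mu\in\Gamma$, and (7) gives $\ell_i(\mu)\le21$ for all $i$.

**Step 3.** Conditional on $S$, each machine has expected load at most 21. By (6), its load exceeds 22 with probability at most $2e^{-2m^3}$.

The total time is at most $2+22$, except with probability at most $2(m^{4m+1}+m+1)e^{-2m^3}$. This is less than $1/10$ for all $m\ge2$. $\square$

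*Proof of Theorem 2.* Run the filter of Proposition 12 for 24 time units. Route the unfinished jobs to the procedure of Proposition 11, with $B=16q$ and freshly drawn budgets.

Suppose the input is feasible and the filter succeeds. Then every routed job is certified to have size greater than $m^{-8}$. By (2), there are at most $m^9\le2^B$ such jobs. The trial thus succeeds with probability at least $(9/10)^2>3/4$. Its length is

$$24+132\lceil3B/\log_2B\rceil=O(\log m/\log\log m).$$

Apply Lemma 6. $\square$

## 6. The randomized lower bound

*Proof of Theorem 3.* For large $m$, let $K$ be the largest integer with $(256K^2)^K\le m$. Then $K=\Theta(\log m/\log\log m)$. Put $Q=256K^2$ and $n=Q^{K-1}$.

**The instance.** For $h=1,\dots,K$, create $8KQ^{K-h}$ machines of speed $2^h$. This uses at most $16KQ^{K-1}\le m$ machines. Give the remaining machines speed 2. For $h\ge1$, the machines of speed greater than $2^h$ have total speed

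$$S_h=\sum_{g=h+1}^K8K\,2^gQ^{K-g}\le32K\,2^hQ^{K-h-1}.$$

Draw the $n$ sizes independently from $\{2,4,\dots,2^K\}$, with $\Pr[p_j\ge2^h]=Q^{1-h}$.

The expected number of jobs of size $2^h$ is at most $Q^{K-h}$. By Markov's inequality and a union bound, with probability at least $7/8$ there are at most $8KQ^{K-h}$ of them for every $h$. In that case each job can have its own machine of speed equal to its size, which gives makespan 1. Call such an instance *easy*.

Call a job *giant* if its size is $2^K$. Each job is giant with probability $1/n$, so a giant exists with probability at least $1-1/e$.

**Giants rarely finish early.** Fix a deterministic preemptive algorithm and let $\tau=K/4$. *Layer $h$* of a job is the part of its work between $2^{h-1}$ and $2^h$.

Consider the run in which $p_j$ is replaced by $2^K$ and the other sizes are unchanged. Let $Y_{jh}$ be the amount of layer $h$ of job $j$ that this run processes by time $\tau$ on machines of speed greater than $2^h$. By construction, $Y_{jh}$ depends only on the other sizes.

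If $p_j\ge2^h$, the true run agrees with this run until $j$ has received work $2^h$. In that case $Y_{jh}$ is also the amount processed in the true run. The capacity of these machines gives

$$\sum_j\mathbf 1\{p_j\ge2^h\}\,Y_{jh}\le\tau S_h.$$

Taking expectations and using independence,

$$\sum_j\frac{\mathbb EY_{jh}}{2^h}\le\frac{Q^{h-1}\tau S_h}{2^h}\le\frac{32K\tau n}{Q}.$$

Put $Z_j=\sum_{h=1}^KY_{jh}/2^h$. Then $\sum_j\mathbb EZ_j\le32K^2\tau n/Q=\tau n/8$.

Suppose a giant $j$ completes by time $\tau$. In each layer $h$, it received work $2^{h-1}-Y_{jh}$ at speed at most $2^h$. Hence $\tau\ge K/2-Z_j$, that is, $Z_j\ge\tau$. Since $Z_j$ is independent of $p_j$,

$$\Pr[\text{some giant completes by time }\tau]\le\sum_j\frac1n\cdot\frac{\mathbb EZ_j}{\tau}\le\frac18.$$

**Conclusion.** With probability at least $1-1/e-1/8-1/8>1/3$, the instance is easy and the algorithm's makespan exceeds $K/4$. The same holds for a randomized algorithm, by averaging over its random bits. So some fixed easy instance has expected makespan at least $K/12$. $\square$

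## 7. The leading constant with preemption

*Proof of Theorem 4.* **Upper bound.** At all times, run a maximum-weight matching between machines and unfinished jobs, with weights $s_{ij}$. Let $M(t)$ be its weight at time $t$, and let $P(t)$ be the total remaining work.

The optimal schedule never processes the jobs that we have not finished at time $t$ at a total rate above $M(t)$. Hence $P(t)\le M(t)\cdot\mathrm{OPT}$. Also, $M(t)\ge1$ while any job remains. So $P$ decreases at rate at least $\max\{P/\mathrm{OPT},1\}$.

Since $P(0)\le m\cdot\mathrm{OPT}$, we have $P\le\mathrm{OPT}$ at time $\mathrm{OPT}\cdot\ln m$. All jobs finish at most OPT time units later.

**Lower bound.** The adversary retires machines one at a time, in the spirit of [2]. Let $d=\lceil\ln m\rceil\ge2$. Create one job for each $d$-element set of machines. It has speed 1 on that set and speed 0 elsewhere. Fix $\eta>0$.

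The adversary maintains a set $V$ of machines, initially all of them. A job is *open* if all its machines belong to $V$. Open jobs do not complete. For $i\in V$, let $y_i$ be the total work received so far, on any machine, by the open jobs whose sets contain $i$.

When some $y_i$ reaches 1, the adversary removes $i$ from $V$. In case of a tie, it removes one machine and recomputes the other values. Each job closed by the removal gets size equal to its received work plus $\eta$, and is assigned to $i$ in the offline schedule.

Let $k=|V|$, and let $X$ be the total work that jobs have received while open. Each removal closes jobs with total work exactly 1, so

$$X=m-k+\frac1d\sum_{i\in V}y_i.$$

Since $0\le y_i\le1$,

$$(1-1/d)\,k\le m-X\le k.$$

Only machines in $V$ can process open jobs. So $X$ grows at rate at most $k\le(m-X)/(1-1/d)$. It follows that $m-X\ge me^{-t/(1-1/d)}$ at time $t$. At time $\tau=(1-1/d)\ln(m/d)$, we therefore have $k\ge m-X\ge d$, and some job is still open.

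At this time, give each open job size equal to its received work plus $\eta$, and assign it offline to any of its machines. All sizes are consistent with the run up to time $\tau$. Every machine has offline load at most $1+n\eta$, while the algorithm's makespan exceeds $\tau\ge\ln m-\ln d-1$. Let $\eta\to0$. $\square$

## 8. Total weighted completion time

*Proof of Theorem 5.* Scale time so that every job takes at least one unit on its fastest machine. Let $C_j^*\ge1$ be the completion times in an optimal preemptive schedule, and let $Z^*=\sum_jw_jC_j^*$.

For $k=0,1,\dots$, use the interval $[132\cdot2^k,\,132\cdot2^{k+1})$ for one market round with time unit $2^k$. Its input $A$ consists of the jobs that are released and unfinished at its start. Use budgets $a_j=w_j$ and $\varepsilon=\sum_{j\in A}w_j$, and idle if $A$ is empty.

Let $W_k$ be the weight of all jobs, released or not, that are unfinished when round $k$ starts. Let $W_k^*$ be the weight of the jobs with $C_j^*>2^k$. The jobs with $C_j^*\le2^k$ have been released by the start of round $k$, and they form a feasible set for time unit $2^k$. Corollary 10 gives

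$$W_{k+1}\le W_k/4+W_k^*.$$

We also have $W_0\le Z^*$ and

$$\sum_{k\ge0}2^kW_k^*=\sum_jw_j\sum_{k\ge0:\,2^k<C_j^*}2^k\le2Z^*.$$

Thus every partial sum $\Sigma=\sum_{k=0}^N2^kW_k$ satisfies $\Sigma\le Z^*+\Sigma/2+4Z^*$, so $\Sigma\le10Z^*$. The algorithm's cost is the integral of its unfinished weight over time. This is at most

$$132\Big(W_0+\sum_{k\ge0}2^kW_k\Big)\le1452\,Z^*.\qquad\square$$
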